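# Grain boundaries of $L^r$-optimal quantizers and the remainder in the two-dimensional Zador theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P$ have a smooth positive density on the sphere, or on the plane with hyper-exponential tails, and let $r>0$. We prove that the relative remainder in Zador's theorem is positive and of exact order $n^{-1/2}$, and that the number of non-hexagonal Voronoi cells of an $L^r$-optimal $n$-quantizer is of exact order $\sqrt n$. Along subsequences, the orientation of the hexagons converges to a field of bounded variation. A positive proportion of the non-hexagonal cells accumulates on the jump set of this field. For normal distributions and for the uniform distribution on the sphere, the jump set has infinite length in every disc. As an application, the polyhedra with $n$ faces and least isoperimetric quotient have of order $\sqrt n$ non-hexagonal faces.

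*Keywords:* grain boundary; isoperimetric polyhedra; optimal quantization; quasiconformal map; Voronoi cell; Zador theorem

## 1. Introduction

This paper describes the geometric structure of optimal quantizers in dimension two. Pagès and Sagna [21] studied the maximal radius as a first step toward understanding this structure beyond dimension one. Junglen [19] then found the sharp rate of the radius for radial exponential tails, and Graf, Luschgy and Pagès [13] estimated the weights and inertia of the cells. Our subject is the way the cells fit together.

Let $\mathbb M$ be the Euclidean plane or the unit sphere $S^2$, with geodesic distance $d$ and area element $dx$. Let $P=f\,dx$ be a probability distribution and let $r>0$. The quantization error at level $n$ is given by
$$e_{n,r}^r(P)=\min\Big\{\int d(x,\alpha)^r f(x)\,dx:\ \alpha\subset\mathbb M,\ \operatorname{card}\alpha\le n\Big\}.$$
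A minimizer is called an $L^r$-optimal $n$-quantizer. The Voronoi cell of $a\in\alpha$ is $V_a=\{x:d(x,a)=d(x,\alpha)\}$, and $k_a$ denotes its number of sides. We always assume the following.

**(H)** The density $f$ is positive and of class $C^2$. If $\mathbb M=\mathbb R^2$, there are $c_0,C_0,\kappa>0$ such that
$$f(x)\le C_0e^{-c_0|x|^\kappa},\qquad |\nabla\log f(x)|+|\nabla^2\log f(x)|\le C_0(1+|x|)^{C_0}.$$

Let $\mathsf H$ be a regular hexagon of area one centred at $0$, and set
$$J_r=\int_{\mathsf H}|y|^r dy,\qquad Z=\Big(\int f^{2/(r+2)}\Big)^{(r+2)/2},\qquad \rho=(f/Z)^{1/(r+2)},$$
so that $\int\rho^2=1$. The leading term of the error is classical.

**Theorem 1.1 (Zador, Fejes Tóth; see [8, 12, 14, 24]).** *One has $n^{r/2}e_{n,r}^r(P)\to Q_r(P):=J_rZ$.*

The stability theorems of Gruber [14] and G. Fejes Tóth [7] show, in the compact case, that all but $o(n)$ cells are nearly regular hexagons. This is the two-dimensional case of Gersho's conjecture [10]. Quantitative bounds are available in flat settings with constant density: see Bourne, Peletier and Theil [4], and Tisdell, Choksi and Lu [23], who bound the number of non-hexagonal cells on the hexagonal torus.

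In general, the hexagons near $x$ should have area $1/(n\rho(x)^2)$. They are therefore trying to tile the metric $\rho^2ds^2$, whose curvature form is $K\,dx$, with
$$K=K_0-\frac{\Delta\log f}{r+2},\qquad K_0=0\text{ on }\mathbb R^2,\quad K_0=1\text{ on }S^2.$$
Under (H), $K$ is never identically zero. Indeed, $\int K=4\pi$ on the sphere, and on the plane $\log f$ tends to $-\infty$, so it is not harmonic.

For particles on a sphere, the continuum theory of Bowick, Nelson and Travesset [5] and the experiments of Bausch et al. [3] indicate that curvature is relieved by chains of pentagons and heptagons, called grain boundary scars. Their number of cells is of order $\sqrt n$, although Euler's formula requires only twelve pentagons. We know of no earlier proof of this behaviour for optimal quantizers, nor of the order of the remainder in Theorem 1.1, even for the uniform distribution on $S^2$.

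**Theorem 1.2.** *Assume (H), let $r>0$, and let $(\alpha_n)$ be an $L^r$-optimal sequence of $n$-quantizers. There are constants $0<c\le C<\infty$ such that:*

*(a) for all large $n$,*
$$\frac c{\sqrt n}\le n^{r/2}e_{n,r}^r(P)-Q_r(P)\le\frac C{\sqrt n};$$

*(b) for all large $n$,*
$$c\sqrt n\le\operatorname{card}\{a\in\alpha_n:k_a\ne6\}\le C\sqrt n;$$

*(c) for every open set $U$ on which $K$ is not identically zero,*
$$\liminf_n n^{-1/2}\operatorname{card}\{a\in\alpha_n\cap U:k_a\le5\}>0.$$

To locate these cells, we use a conformal coordinate $z=x+iy$: the identity on the plane, or a stereographic projection on the sphere. Define $u$ by $\rho\,ds=e^u|dz|$. Then $\Delta u$ vanishes exactly where $K$ does. For $z\in V_a$, set
$$v_n(z)=\Big(\frac{|b-a|}{b-a}\Big)^6,$$
where $b$ is a nearest neighbour of $a$ in $\alpha_n$. This records the orientation of the cell modulo $\pi/3$. Also set
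$$\mathsf m_n=n^{-1/2}\sum_{a\in\alpha_n,\ k_a\le5}\delta_a .$$

**Theorem 1.3.** *Under the same assumptions, every subsequence has a further subsequence along which $v_n\to v$ in $L^1_{\rm loc}(\mathbb C)$ and $\mathsf m_n\to\mathsf m$ vaguely. The limits have the following properties.*

*(a) The field $v$ is locally of bounded variation and $|v|=1$. In particular, its jump set $\Gamma$ is countably $1$-rectifiable.*

*(b) The diffuse part of its derivative is $6iv\,(u_x\,dy-u_y\,dx)$. There is no Cantor part.*

*(c) Every Borel subset of $\Gamma$ of positive length has positive $\mathsf m$-measure.*

*(d) $\Gamma$ has infinite length in every open set on which $K$ is not identically zero.*

**Remarks.**

- For $\mathcal N(0,\Sigma)$ one has $K=\operatorname{tr}(\Sigma^{-1})/(r+2)$, and for the uniform distribution on $S^2$ one has $K=1$. In both cases Theorems 1.2(c) and 1.3(d) apply to every disc.
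- Theorem 1.3(b) says that, apart from its jumps, the orientation follows parallel transport for $\rho^2ds^2$. Thus an optimal quantizer is a polycrystal, and $\Gamma$ is its network of grain boundaries.
- Lauteri and Luckhaus [20] and Fortuna, Garroni and Spadaro [9] obtained grain boundaries, and the energy law of Read and Shockley [22], from an elastic model with dislocations in the flat plane. These are the closest analogues of Theorem 1.3(a) and (b) known to us. Here no reference lattice is given, and the proof is different.

Section 2 compares the quantization error with the shape of the cells. Section 3 proves the upper bound by superposing grain boundaries at all dyadic scales. Section 4 attaches a meromorphic function to a quantizer, with poles at cells having fewer than six sides. The lower bounds, Theorem 1.3 and the application to polyhedra follow from the study of this function.

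**Notation (additional).** The constants $c,C>0$ may change from line to line and never depend on $n$ or on the small parameters $\varepsilon,\eta$. We write $\partial,\bar\partial$ for the complex derivatives and $\mathcal H^1$ for length. The triangular lattice of covolume one with a real shortest vector is denoted by $\Lambda$. Its minimal distance is $1.07\ldots$ and its covering radius is $0.62\ldots$.

## 2. Preliminary results on the cells

For small $\varepsilon>0$, put
$$h=\varepsilon/\rho,\qquad \Omega_t=\{h\le t\varepsilon^{1/4}\},\qquad \Omega=\Omega_1 .$$
On the sphere these sets are all of $\mathbb M$ for small $\varepsilon$. They serve only to cut off the tails in the plane.

By (H), some power $\ell_\varepsilon\ge1$ of $\log(1/\varepsilon)$ bounds both the area of the unit neighbourhood of $\Omega_3$ and the first two derivatives of $\log h$ there. Hence, for fixed $M$,
$$h(y)=(1+o(1))h(x)\quad\text{uniformly for }x\in\Omega_3,\ y\in B(x,Mh(x)).\tag{2.1}$$
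Moreover,
$$\int_{\mathbb M\setminus\Omega_{1/2}}h^{-2}\le\varepsilon^{-2}(2\varepsilon^{3/4})^{3/2}\int\rho^{1/2}=o(1/\varepsilon).\tag{2.2}$$

Let $\lambda=(1+r/2)J_r$ and $\mu=rJ_r/2$. The *excess* of a finite set $\alpha$ is
$$\mathcal E(\alpha)=\int\Big(\frac{d(x,\alpha)^r}{h(x)^r}-\lambda\Big)\frac{dx}{h(x)^2}+\mu\operatorname{card}\alpha .$$
An optimal $n$-quantizer has exactly $n$ points. For $\varepsilon=n^{-1/2}$, we therefore have
$$\mathcal E(\alpha_n)=\frac nZ\big(n^{r/2}e_{n,r}^r(P)-Q_r(P)\big).\tag{2.3}$$

Call $\alpha$ an *$L$-net* if
$$d(x,\alpha)\le Lh(x)\quad(x\in\Omega_2),\qquad d(a,\alpha\setminus\{a\})\ge h(a)/L\quad(a\in\alpha\cap\Omega).$$
By (2.1) and the convexity of the cells, we then have
$$B(a,h(a)/(2L))\subset V_a\subset B(a,2Lh(a))\qquad(a\in\alpha\cap\Omega).$$
For such $a$, let $V_a^*$ be the cell recentred at $a$ and dilated by $1/h(a)$. On the sphere, we first project it from the centre onto the tangent plane at $a$. In both cases $V_a^*$ is a convex plane polygon with $k_a$ sides.

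For a convex polygon $V$, let $s(V)=1$ if $V$ is not a hexagon. Otherwise, let $s(V)$ be the minimum of $1$ and the Hausdorff distance from $V$ to the nearest rotation of $\mathsf H$. Put $s_a=s(V_a^*)$ for $a\in\Omega$, put $s_a=1$ for $a\notin\Omega$, and define
$$\mathcal D(\alpha)=\sum_{a\in\alpha}s_a^2 .$$
In particular, $\mathcal D(\alpha)$ bounds the number of non-hexagonal cells.

**Proposition 2.1.** *Fix $L$. Every $L$-net satisfies*
$$c\,\mathcal D(\alpha)-o(1/\varepsilon)\le\mathcal E(\alpha)\le C\,\mathcal D(\alpha)+o(1/\varepsilon)+\int_{\mathbb M\setminus\Omega_{1/2}}\frac{d(x,\alpha)^r}{h^{r+2}}\,dx.\tag{2.4}$$
*If $\mathcal D(\alpha)=O(1/\varepsilon)$, then $\operatorname{card}\alpha=\varepsilon^{-2}+O(\varepsilon^{-3/2})$.*

The proof rests on a quantitative form of Fejes Tóth's moment inequality [8], in the spirit of [4, 7, 14]. Put $I(V)=\int_V(|y|^r-\lambda)\,dy+\mu$.

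**Lemma 2.1.** *There is $\gamma\in(0,\mu/4)$, depending only on $r$, with the following property. If $V$ is a convex $k$-gon and $B(0,1/M)\subset V\subset B(0,M)$, then*
$$I(V)+\gamma(k-6)\ge c\,s(V)^2,\qquad I(V)\le C\,s(V)^2,$$
*where $c$ and $C$ depend only on $r$ and $M$.*

**Proof.** *Step 1.* Let $g(t)=\lambda t^2/2-t^{r+2}/(r+2)$. Consider a side whose line is at distance $p$ from $0$. It is seen from $0$ under an interval $A\subset(-\pi/2,\pi/2)$ of angles, measured from its normal. The corresponding triangle contributes $\int_Ag(p\sec\phi)\,d\phi$ to $\mu-I(V)$. As a function of $p$, this has a unique, non-degenerate maximum, equal to
$$\Psi(A)=c_r\Big(\int_A\sec^2\Big)^{1+2/r}\Big(\int_A\sec^{r+2}\Big)^{-2/r}.$$
Let $\psi(\theta)=\Psi([0,\theta])$, let $p(\theta)$ be the maximizer, and put $R=p(\theta)\sec\theta$. Then
$$\psi'(\theta)=g(R),\qquad \lambda R^{-r}=\int_0^1(\cos^2\theta+t^2\sin^2\theta)^{r/2}dt .$$
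Thus $R'>0$ and $g'(R)=R(\lambda-R^r)<0$, so $\psi''<0$ on $(0,\pi/2)$. Also, $\psi$ tends to $0$ at both endpoints.

Let $A$ have length $2\theta$. If $0\in A$, splitting $A$ at $0$ gives $\Psi(A)\le2\psi(\theta)$, with equality only when $A$ is symmetric. Otherwise we may assume $A=[t,t+2\theta]$ with $t>0$. Let $q_t$ be the function $\sec^2(t+\cdot)$ on $[0,2\theta]$, normalized to have integral one. The ratio $q_t/q_0$ is increasing, so $q_t-q_0$ changes sign once, from negative to positive. Since $q_0$ is increasing,
$$\int(q_t^{1+r/2}-q_0^{1+r/2})\ge(1+r/2)\int q_0^{r/2}(q_t-q_0)\ge0 .$$
Hence $\Psi(A)\le\psi(2\theta)<2\psi(\theta)$.

*Step 2.* Summing over the sides and using concavity, we get
$$\mu-I(V)\le T(k):=2k\psi(\pi/k),$$
with equality exactly for the centred regular $k$-gon of the best size. A centred regular hexagon of area $t$ has $I=J_rt^{1+r/2}-\lambda t+\mu$, whose minimum is $0$, attained at $t=1$. Therefore $T(6)=\mu$.

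The function $T$ is increasing and strictly concave on $(2,\infty)$, and $T(2+)=0$. Consequently $\gamma:=T'(6)$ belongs to $(0,\mu/4)$, and $\mu+\gamma(k-6)-T(k)\ge c$ for all integers $k\ge3$ other than $6$. Since $I(V)\le C$, this settles the case $k\neq6$.

For $k=6$, compactness reduces both claims to the case where $s(V)$ is small. The vertices of $V$ are then within $Cs(V)$ of those of a rotation of $\mathsf H$. Cut $V$ into twelve right triangles, with angles $\theta_i$ at $0$ and adjacent legs $p_i$. Since $\sum\theta_i=2\pi$, Step 1 shows that $I(V)$ is comparable to
$$\sum_i(\theta_i-\pi/6)^2+\sum_i(p_i-p(\theta_i))^2 .$$
This sum is comparable to $s(V)^2$. ∎

**Proof of Proposition 2.1.** Write $\mathcal E(\alpha)=\sum_aE_a$, where $E_a$ is $\mu$ plus the integral over $V_a$. For $a\in\Omega$, a Taylor expansion of $\rho$ gives
$$E_a=I(V_a^*)+h(a)\,\nabla\log\rho(a)\cdot\int_{V_a^*}y\big((r+2)|y|^r-2\lambda\big)dy+O(\ell_\varepsilon^2h(a)^2).$$
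On the sphere, the central projection changes distances and areas by factors $1+O(h(a)^2)$, which the remainder absorbs. The integral displayed vanishes on rotations of $\mathsf H$, so it is $O(s_a)$. Lemma 2.1 now gives
$$E_a+\gamma(k_a-6)\ge cs_a^2-C\ell_\varepsilon^2h(a)^2,\qquad E_a\le Cs_a^2+C\ell_\varepsilon^2h(a)^2 .$$
By separation, $\sum_{a\in\Omega}h(a)^2\le C\ell_\varepsilon$.

The cells with $a\notin\Omega$ do not meet $\Omega_{1/2}$. They have at least two sides, because a net is not contained in a line. Thus
$$E_a+\gamma(k_a-6)\ge\mu-4\gamma-\lambda\int_{V_a}h^{-2}\qquad(a\notin\Omega).$$
The adjacency graph of the cells is simple and planar, so $\sum_a(k_a-6)\le0$. Summing and using (2.2) proves the first inequality in (2.4). The second follows by dropping the term in $\lambda$ for $a\notin\Omega$.

Finally, $\Omega$ contains at most $C\varepsilon^{-2}$ points of $\alpha$, and each satisfies $|1-\int_{V_a}h^{-2}|\le Cs_a+C\ell_\varepsilon h(a)$. There are at most $\mathcal D(\alpha)$ other points. The last claim follows from $\int h^{-2}=\varepsilon^{-2}$, (2.2) and the Cauchy–Schwarz inequality. ∎

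Optimal quantizers are nets. On compact sets this kind of property is known [13, 15]. The Appendix proves the version we need, with a slightly more general cost for use in Section 4.2.

**Proposition 2.2.** *Let $\omega:[0,\infty)\to[0,\infty]$ be non-decreasing, with $\omega(t)\sim t^r$ as $t\to0$. Suppose that $\alpha_n$ minimizes $\int\omega(d(x,\alpha))f\,dx$ among sets of at most $n$ points, and that the minimum is $O(n^{-r/2})$. Then there is $L$ such that, for all large $n$, $\alpha_n$ is an $L$-net for $\varepsilon=n^{-1/2}$.*

## 3. Asymptotic upper bound for the error

### 3.1. Main result on the upper bound

**Theorem 3.1.** *If $\alpha_n$ is $L^r$-optimal and $\varepsilon=n^{-1/2}$, then $\mathcal E(\alpha_n)\le C/\varepsilon$ for all large $n$.*

This follows from a local result on bending a lattice. Say that a set $\beta$ is *$s$-hexagonal with mesh $h_0$* on a ball $B$ if $\beta\cap B=T^{-1}(\Lambda)$ for a map $T:B\to\mathbb C$ satisfying
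$$\big|\,h_0|T(y)-T(y')|-d(y,y')\,\big|\le s\,d(y,y')\qquad(y,y'\in B).$$

**Theorem 3.2.** *Let $S=[0,1]^2$, let $\|u\|_{C^2(S)}\le A$, and let $0<\eta<1$. There are a set $\beta\subset S$ and a Borel function $\sigma:S\to[\sqrt\eta,1]$ such that*
$$\int_S\sigma^2\le C(A)\,\eta$$
*and the following holds. Whenever $\sigma(z)<1$, the ball $B(z,20\eta e^{-u(z)})$ is contained in $S$, and $\beta$ is $\sigma(z)$-hexagonal on it with mesh $\eta e^{-u(z)}$.*

We first deduce Theorem 3.1, and prove Theorem 3.2 in Section 3.2.

**Proof of Theorem 3.1.** *Step 1: patching.* We construct $\beta\subset\mathbb M$ and $\sigma:\mathbb M\to(0,1]$, with $\sigma=1$ outside $\Omega$, such that
$$\int\sigma^2h^{-2}\le C/\varepsilon,\tag{3.1}$$
and such that $\beta$ is $\sigma(x)$-hexagonal with mesh $h(x)$ on $B(x,10h(x))$ whenever $\sigma(x)<1$.

On the sphere, apply Theorem 3.2 with $\eta=\varepsilon$ in two stereographic squares, each covering a hemisphere. Keep from each construction the part lying in its hemisphere. The conformal factors vary by $1+O(\varepsilon)$ on the relevant balls. It therefore suffices to replace $\sigma$ by $\min(1,C\sigma)$, and by $1$ within distance $C\varepsilon$ of the equator.

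In the plane, divide each square $U$ of the integer grid into $N_U^2$ equal squares. By (H), we can choose $N_U$, growing polynomially with the distance from $U$ to $0$, so that on each small square $x_0+S/N_U$ the function
$$z\mapsto\log\big(\rho(x_0+z/N_U)/\rho(x_0)\big)$$
has $C^2$ norm at most $1$. Apply Theorem 3.2 to this function on each small square meeting $\Omega$, with $\eta=N_Uh(x_0)=o(1)$. Such a square contributes to (3.1) at most
$$C/\eta\le C\varepsilon^{-1}N_U\int_{x_0+S/N_U}\rho .$$
These bounds sum to $O(1/\varepsilon)$ by (H). The complement of $\Omega$ is controlled by (2.2).

*Step 2: making a net.* Fix a small absolute constant $s_0$, and call $x$ *good* if $\sigma(x)\le s_0$. Keep only the points of $\beta$ lying in $B(x,5h(x))$ for some good $x$. Each such point is at distance at least $h(x)$ from the rest of $\beta$.

Put $\bar h=\min(h,\varepsilon^{1/4})$, a function with Lipschitz constant $o(1)$. Let $B_\varepsilon$ be the whole sphere, or the disc $B(0,\varepsilon^{-1/8})$ in the plane. Extend the retained points to a maximal set $\alpha\subset B_\varepsilon$ satisfying
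$$d(a,b)\ge0.9\min(\bar h(a),\bar h(b))\qquad(a\ne b).$$
Then $d(\cdot,\alpha)\le\bar h$ on $B_\varepsilon$, and $\alpha$ is a $2$-net. It has $O(\varepsilon^{-3/4})$ points outside $\Omega$.

If $x$ is good, every point of $B(x,4h(x))$ is within $0.7h(x)$ of a retained point. Hence no point was added in this ball, and $\alpha=\beta$ there. After rescaling, the mutual distances of these points differ by $O(\sigma(x))$ from those of the corresponding points of $\Lambda$. Exactly three Voronoi cells of $\Lambda$ meet at each vertex, so their shape is stable under such a perturbation. (On the sphere, the additional error $O(\varepsilon^2)$ is smaller than $\sigma$.) Consequently
$$s_a\le C\sigma(x)\qquad(a\in\alpha\cap\Omega,\ x\in V_a),$$
the inequality being trivial when $x$ is not good. Since $\int_{V_a}h^{-2}\ge c$, (3.1) gives $\mathcal D(\alpha)\le C/\varepsilon$. By Proposition 2.1, $\operatorname{card}\alpha=\varepsilon^{-2}+O(\varepsilon^{-3/2})$.

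*Step 3: adjusting the cardinality.* Perform Steps 1 and 2 with the parameters $\varepsilon(1\mp M\sqrt\varepsilon)$, obtaining sets $\alpha^\pm$. For a large fixed $M$,
$$\operatorname{card}\alpha^-\le n\le\operatorname{card}\alpha^+ .$$
Returning to the parameter $\varepsilon$ dilates the rescaled cells by $1+O(\sqrt\varepsilon)$. So we still have $\mathcal D(\alpha^\pm)\le C/\varepsilon$.

Let $l$ be the first coordinate on the plane, or the latitude on the sphere. For $t\in\mathbb R$, put
$$\alpha^t=\{a\in\alpha^+:l(a)\le t\}\cup\{a\in\alpha^-:l(a)>t+\bar h(a)\}.$$
These sets are $L$-nets for a fixed $L$. Uniformly in $t$, only $O(1/\varepsilon)$ points of $\alpha^\pm$ satisfy $|l(a)-t|\le C\bar h(a)$, because the integrals of $\rho$ along the level curves of $l$ are bounded. The other points of $\alpha^t\cap\Omega$ keep their former cells. Thus $\mathcal D(\alpha^t)\le C/\varepsilon$.

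As $t$ increases, $\alpha^t$ passes from $\alpha^-$ to $\alpha^+$, and its cardinality has jumps $O(1/\varepsilon)$. We can therefore choose $t$ with
$$n-C/\varepsilon\le\operatorname{card}\alpha^t\le n .$$

In the plane, $d(x,\alpha^t)\le Ch(x)$ for $|x|\le\varepsilon^{-1/8}/2$, and $d(x,\alpha^t)\le|x|+1$ everywhere. By (2.2) and (H), the last integral in (2.4) is $o(1/\varepsilon)$. Hence $\mathcal E(\alpha^t)\le C/\varepsilon$, and optimality gives
$$\mathcal E(\alpha_n)\le\mathcal E(\alpha^t)+\mu(n-\operatorname{card}\alpha^t)\le C/\varepsilon.\qquad\blacksquare$$

### 3.2. Superposition of grain boundaries

According to Read and Shockley [22], a boundary between two lattices differing by a small angle $\theta$ costs about $\theta\log(1/\theta)$ per unit length. At generation $k$ we use boundaries of total length $O(2^k)$ and angle $O(4^{-k})$, so the costs are summable. The generations are added in the group $\mathbb C/\Lambda$. Their singularities are controlled by an averaging argument of the kind used by Hardt, Kinderlehrer and Lin [16].

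**Proof of Theorem 3.2.** *Step 1: piecewise holomorphic approximation.* For a dyadic square $Q\subset S$ of side $2^{-k}$ and centre $z_Q$, put
$$L_Q(z)=u(z_Q)+i\theta_Q+2\,\partial u(z_Q)(z-z_Q).$$
Here $\theta_S=0$, and $\theta_Q=\operatorname{Im}L_{Q'}(z_Q)$ if $Q'$ is the parent of $Q$. The real part of $L_Q$ is the first-order Taylor polynomial of $u$. The affine function $L_Q-L_{Q'}$ has value $O(4^{-k})$ at $z_Q$ and slope $O(2^{-k})$.

Define $g_k=e^{L_Q}$ on each square $Q$ of generation $k$. Inside these squares,
$$\big||g_k|-e^u\big|\le C4^{-k},\qquad|g_k-g_{k-1}|\le C4^{-k},\qquad|(g_k-g_{k-1})'|\le C2^{-k}.\tag{3.2}$$
Let $P_0$ be a primitive of $g_0$. For $k\ge1$, let $P_k$ be a primitive of $g_k-g_{k-1}$ on each square of generation $k$. Choose $m$ with $4^{-m}\le\sqrt\eta$.

*Step 2: removing the jumps modulo $\Lambda$.* Fix a basis $b_1,b_2$ of $\Lambda$ and write $P_k/\eta=p_{k,1}b_1+p_{k,2}b_2$ with $p_{k,j}$ real. Put $w_k=4^k\eta$. By (3.2), $|\nabla p_{k,j}|\le C/w_k$ inside each square.

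Choose a smooth $\chi_k:S\to[0,1]$ which vanishes near the grid lines of generation $k$, equals $1$ at distance at least $w_k$ from them, and satisfies $|\nabla\chi_k|\le C/w_k$. For a parameter $\xi$ in the unit disc, set
$$\zeta_{k,j}=1-\chi_k+\chi_ke^{2\pi ip_{k,j}}+\chi_k(1-\chi_k)\xi .$$
These functions are smooth on $S$, with $|\zeta_{k,j}|\le2$ and $|\nabla\zeta_{k,j}|\le C/w_k$. Where none of them vanishes, define
$$W=\frac{P_0}\eta+\sum_{k=1}^m\sum_{j=1}^2\frac{\arg\zeta_{k,j}}{2\pi}\,b_j\ \in\mathbb C/\Lambda,$$
and let $\beta=W^{-1}(0)$.

Put $C_1=20e^A$. Let $T_k$ be the set of points of $S$ within $(1+C_1)w_k$ of the grid lines of generation $k$. Its area is at most $C8^k\eta$. Define
$$\sigma_0=\sqrt\eta+\sum_{k=1}^m\sum_{j=1}^2\frac{4^{-k}}{|\zeta_{k,j}|}\mathbf 1_{T_k}.$$
Suppose that $\sigma_0(z)$ is smaller than a suitable constant and that $B=B(z,C_1\eta)\subset S$. We claim that $W$ is defined on $B$ and that
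$$|\eta\,DW-g_m(z)|\le C\sigma_0(z)\quad\text{on }B,\tag{3.3}$$
where $g_m(z)$ acts by complex multiplication.

If $z\notin T_k$, then $\chi_k=1$ on $B$. Generation $k$ contributes $g_k-g_{k-1}$ to $\eta DW$, and this differs from its value at $z$ by at most $C2^{-k}\eta$. The same bound holds for the contribution $g_0$ of $P_0$.

If $z\in T_k$, then $|\zeta_{k,j}(z)|\ge4^{-k}/\sigma_0(z)$, whereas $\zeta_{k,j}$ varies by at most $C4^{-k}$ on $B$. Thus $|\zeta_{k,j}|\ge|\zeta_{k,j}(z)|/2$ on $B$. Both the contribution of generation $k$ and $|g_k(z)-g_{k-1}(z)|$ are then at most $C\sum_j4^{-k}/|\zeta_{k,j}(z)|$. Summing over $k$ proves (3.3).

Lift $W$ to a map from $B$ to $\mathbb C$. By (3.2) and (3.3), this lift shows that $\beta$ is $C\sigma_0(z)$-hexagonal on $B$ with mesh $\eta e^{-u(z)}$. We take $\sigma=\min(1,C_2\sigma_0)$ with $C_2$ large, and reset $\sigma=1$ within $C_1\eta$ of $\partial S$.

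*Step 3: averaging.* Let $\xi$ be uniformly distributed on the unit disc. If $\chi_k(z)\notin[1/4,3/4]$, then $|\zeta_{k,j}(z)|\ge1/4$. Otherwise $\zeta_{k,j}(z)$ is uniformly distributed on a disc of radius at least $3/16$. In both cases $\mathbb P(|\zeta_{k,j}(z)|\le t)\le Ct^2$ for all $t>0$. It follows that
$$\mathbb E\int_{T_k}\min\Big(1,\frac{4^{-k}}{|\zeta_{k,j}|}\Big)^2\le C\,8^k\eta\cdot k16^{-k}=Ck2^{-k}\eta .$$
Since $\min(1,\cdot)$ is subadditive, Minkowski's inequality gives
$$\Big(\mathbb E\int_S\sigma^2\Big)^{1/2}\le C\sqrt\eta\,\Big(1+\sum_{k\ge1}\sqrt{k2^{-k}}\Big)\le C\sqrt\eta .$$
Some value of $\xi$ therefore has the required property. ∎

## 4. Lower estimate and grain boundaries

### 4.1. General result on almost hexagonal nets

The lower estimates use optimality only through an upper bound on $\mathcal D$.

**Theorem 4.1.** *Let $\varepsilon=n^{-1/2}$, and let $\alpha_n$ be $L$-nets with $\mathcal D(\alpha_n)\le C/\varepsilon$. Then the conclusions of Theorem 1.3 and of Theorem 1.2(b), (c) hold.*

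Before proving it, we derive the results of the introduction.

**Proof of Theorems 1.2 and 1.3.** Theorem 3.1 and (2.3) give the upper bound in Theorem 1.2(a). By Proposition 2.2, the $\alpha_n$ are $L$-nets. By (2.4), $\mathcal D(\alpha_n)\le C\sqrt n$, so Theorem 4.1 applies. In particular, at least $c\sqrt n$ cells are not hexagons, and $\mathcal D(\alpha_n)\ge c\sqrt n$. Using (2.4) again, we get $\mathcal E(\alpha_n)\ge c\sqrt n$ for large $n$. By (2.3), this is the lower bound in Theorem 1.2(a). ∎

Theorem 4.1 rests on two lemmas. Fix a disc $D$ in the conformal chart; constants may now depend on $D$. A surface glued from equilateral triangles carries a meromorphic differential of degree six, a fact used for instance in [17]. The first lemma transfers this differential to $D$.

**Lemma 4.1.** *For large $n$ there are meromorphic functions $F_n$ on $D$, and homeomorphisms $\Phi_n$ of $\mathbb C$ converging locally uniformly to the identity, with the following properties. Put $G_n=e^{-6u}F_n$.*

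*(a) One has*
$$\int_D\min\big(1,(|G_n|-1)^2\big)\le C\varepsilon,\qquad\int_D|F_n|^{1/3}\le C .$$

*(b) Each pole of $F_n$ has order at most $3$ and is of the form $\Phi_n(a)$, with $a\in\alpha_n$ and $k_a\le5$.*

*(c) If $G_n\to v$ in measure on $D$ along a subsequence, then $v_n\to v$ in measure on $D$ along that subsequence.*

**Proof.** *Step 1.* Fix a larger concentric disc $D'$. Take the plane Delaunay triangulation of $\alpha_n$ in the chart, dividing any non-triangular face by diagonals. Stereographic projection preserves circles, so near $D'$ the empty circles are the same in the chart and on $\mathbb M$. Hence the degree of $a$ is at least $k_a$. The triangles meeting $D'$ have sides at least $c\varepsilon$ and circumradius at most $C\varepsilon$. Their angles are therefore bounded below.

On each triangle, let $w$ be an orientation-preserving affine map onto an elementary triangle of $\varepsilon\Lambda$. It is unique up to translations and multiplication by sixth roots of unity. Thus $\nu=\bar\partial w/\partial w$ and $(\partial w)^6$ are well defined. On $D'$ we have $|\nu|\le\nu_0<1$ and $c\le|\partial w|\le C$, with $\nu_0$ independent of $n$.

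For a triangle $\tau$, let $s_\tau$ be the largest $s_a$ among the points of $\alpha_n$ on its circumcircle. If $s_\tau$ is small, all the cells at the corresponding Voronoi vertex have angles close to $2\pi/3$, so there are exactly three of them. The vertices of $\tau$ are then a point $a$ and its reflections in two consecutive sides of $V_a$. Consequently
$$|\nu|+\big||\partial w|-e^u\big|\le C(s_\tau+\varepsilon)\quad\text{on }\tau .$$
This is trivial when $s_\tau$ is not small. Each point of $\alpha_n$ is used by a bounded number of triangles, so
$$\int_{D'}|\nu|^2+(|\partial w|-e^u)^2\le C\varepsilon^2(\mathcal D(\alpha_n)+1)\le C\varepsilon .\tag{4.1}$$
The same description shows that $e^{-6u}(\partial w)^6-v_n\to0$ in measure on $D'$.

*Step 2.* We use the measurable Riemann mapping theorem in the following form [2, Chapter 5]. There is a unique quasiconformal homeomorphism $\Phi=\Phi_n$ of $\mathbb C$ with
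$$\bar\partial\Phi=\nu\mathbf 1_{D'}\,\partial\Phi,\qquad\Phi(z)=z+O(1/z)\quad(z\to\infty).$$
The function $\Phi-z$ is the Cauchy transform of $\bar\partial\Phi$, and $\|\partial\Phi-1\|_2=\|\bar\partial\Phi\|_2$. For fixed $\nu_0$ and $D'$, these maps form a normal family. Every local quasiconformal solution of the same equation is a conformal function of $\Phi$.

The equation gives $\|\bar\partial\Phi\|_2\le\|\nu\|_{L^2(D')}+\nu_0\|\bar\partial\Phi\|_2$. By (4.1),
$$\|\partial\Phi-1\|_2^2+\|\bar\partial\Phi\|_2^2+\|\Phi-z\|_{L^2(D')}^2\le C\varepsilon .\tag{4.2}$$
Hence $\Phi_n$ tends locally uniformly to the identity, and $D\subset\Phi_n(D')$ for large $n$.

Near any point of $D'$ other than a vertex, the maps $w$ can be chosen to form a piecewise affine homeomorphism. There $w=\phi\circ\Phi$ with $\phi$ conformal. The function $F_n=(\phi')^6$ does not depend on the choices, and
$$(\partial w)^6=(F_n\circ\Phi)\,(\partial\Phi)^6\quad\text{a.e.}\tag{4.3}$$
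Around a vertex $a$ of degree $k$, unfold the triangles with $w(a)=0$. The total angle is $k\pi/3$, so $w^{6/k}$ is a single-valued quasiconformal homeomorphism near $a$, with coefficient $\nu$. Write $w^{6/k}=\psi\circ\Phi$, with $\psi$ conformal. Then
$$F_n=(k/6)^6\,\psi^{k-6}(\psi')^6 .$$
So $F_n$ is meromorphic and has order $k-6$ at $\Phi(a)$. Since $k\ge\max(3,k_a)$, this proves (b).

*Step 3.* By (4.3), on $\Phi^{-1}(D)$,
$$\min\big(1,(|G_n\circ\Phi|-1)^2\big)\le C\big((|\partial w|-e^u)^2+|\Phi-z|^2+|\partial\Phi-1|^2\big).$$
The Jacobian of $\Phi$ is at most $2+2|\partial\Phi-1|^2$. A change of variables, with (4.1) and (4.2), proves the first estimate in (a). The second integral in (a) equals the integral of the Jacobian of $w$ over $\Phi^{-1}(D)$, which is bounded.

By Step 1, (4.2) and (4.3), $G_n\circ\Phi_n-v_n\to0$ in measure on compact subsets of $D$. The Jacobian of $\Phi_n$ tends to $1$ in measure, so $|\Phi_n^{-1}(E)|\le2|E|+o(1)$ uniformly over Borel sets $E\subset D$. If $G_n\to v$ in measure, this bound and Lusin's theorem give $G_n\circ\Phi_n\to v$ in measure. This proves (c). ∎

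The measures $\mathsf m_n$ have bounded total mass. By Lemma 4.1(a), we may pass to a subsequence along which, vaguely,
$$\mathsf m_n\to\mathsf m\quad\text{on }\mathbb C,\qquad\varepsilon^{-1}\min\big(1,(|G_n|-1)^2\big)\,dx\,dy\to\mathsf e\quad\text{on }D,$$
where $\mathsf m$ and $\mathsf e$ are finite measures.

Let $\mathcal T$ be the class of smooth functions $\Theta:\mathbb C\to\mathbb C$ which are supported in $\{|\log|\zeta||\le1/2\}$ and holomorphic near the unit circle. Put
$$\|\Theta\|^2=\int_{\mathbb C}\frac{|\bar\partial\Theta(\zeta)|^2}{(|\zeta|-1)^2}.$$
We use these functions in the manner of the entropies of Jin and Kohn [18].

**Lemma 4.2.** *Along a further subsequence, $G_n$ converges in measure on $D$ to a function $v$ with $|v|=1$. For every $\Theta\in\mathcal T$, the distribution on the left below is a measure on $D$, and for every $t>0$,*
$$\big|\bar\partial(\Theta\circ v)+6\,v\,\Theta'(v)\,\bar\partial u\big|\le C\|\Theta\|\,(t\,\mathsf e+t^{-1}\mathsf m)\tag{4.4}$$
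*as measures. The constant does not depend on $\Theta$ or $t$.*

**Proof.** *Step 1.* Let $F_n^\#=|F_n'|/(1+|F_n|^2)$. In the sense of distributions,
$$\Delta\log(1+|F_n|^2)=4(F_n^\#)^2-4\pi\sum_p\delta_p,$$
where $p$ runs over the poles, counted with multiplicity. By Lemma 4.1(a), $\log(1+|F_n|^2)$ is bounded in $L^1(D)$. For non-negative $\varphi\in C_c^\infty(D)$, Lemma 4.1(b) therefore gives
$$\limsup_n\ \varepsilon\int\varphi\,(F_n^\#)^2\le3\pi\int\varphi\,d\mathsf m .\tag{4.5}$$

Regard $G_n$ as a $C^2$ map into the Riemann sphere. Its differential has norm at most $C(1+F_n^\#)$. Let $\omega_0$ be the spherical area form of total mass one, and let $\Upsilon\ge0$ be smooth and compactly supported in $\mathbb C$. With $dA$ the Euclidean area form, $\Upsilon\,dA-(\int\Upsilon)\,\omega_0$ has integral zero on the sphere. It is thus equal to $d\vartheta$ for a smooth one-form $\vartheta$. Integration by parts and (4.5) give
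$$\Big|\int\varphi\,G_n^*(d\vartheta)\Big|\le C_\Upsilon\int|\nabla\varphi|\,(1+F_n^\#)=O(\varepsilon^{-1/2}).$$
The Jacobian of $G_n$ is $|\partial G_n|^2-|\bar\partial G_n|^2$. Also, $\bar\partial G_n=-6G_n\bar\partial u$ is bounded where $\Upsilon(G_n)\ne0$. Bounding $G_n^*\omega_0$ by means of (4.5), we obtain
$$\limsup_n\ \varepsilon\int\varphi\,\Upsilon(G_n)\,|\partial G_n|^2\le C\Big(\int\Upsilon\Big)\int\varphi\,d\mathsf m,\tag{4.6}$$
with $C$ independent of $\Upsilon$ and $\varphi$.

*Step 2.* For $\Theta\in\mathcal T$, the chain rule gives
$$\bar\partial(\Theta\circ G_n)+6\,G_n\,(\partial\Theta)(G_n)\,\bar\partial u=(\bar\partial\Theta)(G_n)\,\overline{\partial G_n}.\tag{4.7}$$
Assume $\Theta\ne0$ and take $\Upsilon=|\bar\partial\Theta|^2/(|\zeta|-1)^2$. The right-hand side of (4.7) has modulus at most
$$\frac{\|\Theta\|}2\left(\frac t\varepsilon\min\big(1,(|G_n|-1)^2\big)+\frac{\varepsilon\,\Upsilon(G_n)|\partial G_n|^2}{t\,\|\Theta\|^2}\right).\tag{4.8}$$
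By Lemma 4.1(a) and (4.6), $\bar\partial(\Theta\circ G_n)$ is bounded in $L^1_{\rm loc}(D)$.

On any smaller disc, the bounded function $\Theta\circ G_n$ is the sum of a holomorphic function and the Cauchy transform of its $\bar\partial$ derivative. The Cauchy transform is a compact operator on $L^1$ of a disc, since it is convolution with a locally integrable kernel. With Montel's theorem, this shows that $(\Theta\circ G_n)$ is relatively compact in $L^1_{\rm loc}(D)$.

Choose $\Theta(\zeta)=\zeta$ near the unit circle. Since $|G_n|\to1$ in measure, a subsequence of $G_n$ converges in measure to some $v$ with $|v|=1$. For an arbitrary $\Theta\in\mathcal T$, we now pass to the limit in (4.7). The bounds (4.6) and (4.8) give (4.4). ∎

**Proof of Theorem 4.1.** Exhaust $\mathbb C$ by discs. Lemmas 4.1(c) and 4.2 and a diagonal argument give $v_n\to v$ in $L^1_{\rm loc}$ and $\mathsf m_n\to\mathsf m$. We check the assertions of Theorem 1.3 on a fixed disc $D$.

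(a) Apply (4.4) with $\Theta$ equal to $\zeta$, and then to $1/\zeta$, near the unit circle. Both $\bar\partial v$ and $\bar\partial\bar v$ are finite measures, so $v\in BV(D)$. Its jump set $\Gamma$ is countably rectifiable [1, Theorem 3.78].

(b) Write $\widetilde D$ for the diffuse part of a derivative, that is, the sum of its absolutely continuous and Cantor parts. Identify $v$ with its approximate limit. The chain rule for $BV$ functions [1, Theorem 3.96] states that $\widetilde D(\Theta\circ v)=D\Theta(v)\,\widetilde Dv$.

Let $\varsigma$ be the diffuse part of the measure $\bar\partial v+6v\,\bar\partial u$. Since $\Theta$ is holomorphic near the unit circle, (4.4) implies
$$|\Theta'(v)|\,|\varsigma|\le C\|\Theta\|(\mathsf e+\mathsf m)\qquad(\Theta\in\mathcal T).\tag{4.9}$$
We show that $|\Theta'|/\|\Theta\|$ can be made arbitrarily large at any point of the circle.

Fix $\chi\in C_c^\infty(-1/2,1/2)$, equal to $1$ near $0$, and put
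$$\Theta_j(\zeta)=\zeta^j\chi(j\log|\zeta|),\qquad j\ge1 .$$
Then $|\bar\partial\Theta_j|\le Cj$, and $\bar\partial\Theta_j$ is supported where $c/j\le||\zeta|-1|\le C/j$. Hence $\|\Theta_j\|^2\le Cj^3$. The $\Theta_j$ are orthogonal for $\|\cdot\|$, because the functions $\bar\partial\Theta_j$ have distinct angular frequencies.

For $|\zeta_0|=1$ and $M\ge1$, set
$$\Theta=\sum_{j=1}^Mj^{-2}\,\bar\zeta_0^{\,j}\,\Theta_j,\qquad H_M=\sum_{j=1}^M\frac1j .$$
Then $\|\Theta\|^2\le CH_M$ and $|\Theta'(\zeta_0)|=H_M$. Partition the circle into finitely many arcs, on each of which one such function satisfies $|\Theta'|\ge H_M/2$. Apply (4.9) on the preimages of these arcs under $v$, and sum. This gives
$$|\varsigma|(D)\le CH_M^{-1/2}(\mathsf e+\mathsf m)(D).$$
Letting $M\to\infty$, we get $\varsigma=0$.

The diffuse part of $\bar\partial v$ is therefore $-6v\,\bar\partial u$. Since $\bar v=1/v$, the chain rule shows that the diffuse part of $\partial v$ is $6v\,\partial u$. Together these give
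$$\widetilde Dv=6iv\,(u_x\,dy-u_y\,dx).\tag{4.10}$$

(c) Let $v^\pm$ be the traces of $v$ on $\Gamma$; they are distinct. The jump part of $\bar\partial v$ has total variation $\frac12|v^+-v^-|\,\mathcal H^1$ on $\Gamma$. Let $B\subset\Gamma\cap D$ be a Borel set with $\mathsf m(B)=0$. Taking $\Theta=\Theta_1$ in (4.4), we find
$$\int_B|v^+-v^-|\,d\mathcal H^1\le Ct\,\mathsf e(D)\qquad\text{for all }t>0 .$$
Hence $\mathcal H^1(B)=0$.

(d) The following argument is related to the piecewise rigidity theorem of [6]. Suppose that $\Delta u$ does not vanish on a disc $D$ and that $\mathcal H^1(\Gamma\cap D)<\infty$. Take a uniformly random translate of the square grid of mesh $t$.

By the slicing theorem [1, Theorem 3.108], almost surely the following holds on every grid line: the approximate limit of $v$ is a function of locally bounded variation, it is continuous off $\Gamma$, and its diffuse derivative is given by (4.10). The mean number of points of $\Gamma\cap D$ on the grid is at most $2\mathcal H^1(\Gamma\cap D)/t$. On the other hand, $D$ contains at least $c/t^2$ grid squares.

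For small $t$ there is thus a square $Q\subset D$, of side $t$, along whose boundary $v$ is continuous and solves $dv=6iv(u_x\,dy-u_y\,dx)$. Going once around $\partial Q$, we obtain
$$6\int_Q\Delta u\in2\pi\mathbb Z .$$
But this integral is non-zero and $O(t^2)$. This contradiction proves (d).

It remains to prove Theorem 1.2(b) and (c). If the lower limit in (c) were zero, some subsequential limit would satisfy $\mathsf m(U)=0$. This is impossible by assertions (c) and (d) just proved. Since $K\not\equiv0$, the lower bound in Theorem 1.2(b) follows. The upper bound follows from $\mathcal D(\alpha_n)\le C\sqrt n$. ∎

### 4.2. Application to the isoperimetric problem for polyhedra

Let $q_n$ be the minimum of $(\text{area})^3/(\text{volume})^2$ over convex polyhedra in $\mathbb R^3$ with at most $n$ faces. By the theorems of Minkowski and Lindelöf (see [8]), minimizers exist and are circumscribed about a ball. Goldberg [11] conjectured that they are *medial* whenever a medial polyhedron with $n$ faces exists. For large $n$, this means that twelve faces are pentagons and all the others are hexagons.

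**Corollary 4.1.** *For all large $n$,*
$$cn^{-3/2}\le q_n-36\pi-\frac{20\sqrt3\,\pi^2}n\le Cn^{-3/2}.$$
*Every minimizer has at most $C\sqrt n$ non-hexagonal faces, and at least $c\sqrt n$ faces with fewer than six sides. In particular, Goldberg's conjecture fails for every sufficiently large $n$.*

**Proof.** Consider a polyhedron circumscribed about the unit ball, and let $\alpha\subset S^2$ be its set of points of tangency. Its faces project radially onto the Voronoi cells of $\alpha$. Its area is three times its volume, so its isoperimetric quotient is
$$9\int_{S^2}\sec^3d(x,\alpha)\,dx=36\pi+\frac{27}2\int_{S^2}\omega(d(x,\alpha))\,dx .$$
Here $\omega(t)=\frac23(\sec^3t-1)$ for $t<\pi/2$, and $\omega(t)=\infty$ otherwise. We have $\omega(t)\ge t^2$, and $\omega(t)=t^2+O(t^4)$ near $0$.

Let $P$ be uniform and $r=2$. Optimal quadratic quantizers are nets, so using them as competitors gives
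$$4\pi e_{n,2}^2(P)\le\min_{\operatorname{card}\alpha\le n}\int\omega(d(x,\alpha))\,dx\le4\pi e_{n,2}^2(P)+O(n^{-2}).$$
Since $Z=4\pi$ and $J_2=5/(18\sqrt3)$, Theorem 1.2(a) gives the estimate for $q_n$.

The same inequalities show that a minimizing set has $\mathcal E(\alpha)\le C\sqrt n$. It is a net by Proposition 2.2, so $\mathcal D(\alpha)\le C\sqrt n$ by (2.4). Theorem 4.1 therefore applies to every sequence of minimizers. Choosing for each $n$ a minimizer with the fewest faces having at most five sides makes the lower bound uniform. ∎

### 4.3. A conjecture about the sharp constant

Our results determine orders of magnitude, and they leave two questions open. We conjecture that
$$\sqrt n\,\big(n^{r/2}e_{n,r}^r(P)-Q_r(P)\big)$$
converges, and that its limit is the minimum of a line energy on $\Gamma$ over the fields satisfying (4.10). We also expect that $\mathsf m$ is carried by $\Gamma$. Theorem 1.3 shows only that a positive part of $\mathsf m$ lies there.

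## Appendix

**Proof of Proposition 2.2.** Write $\mathcal C(\alpha)=\int\omega(d(x,\alpha))f\,dx$. Adding a point strictly decreases the cost, so $\operatorname{card}\alpha_n=n$. Since the cost tends to zero, $d(\cdot,\alpha_n)\to0$ uniformly on compact sets. Define $t=t_n$ by
$$t^{r+2}=\min_{a\in\alpha_n}\big(\mathcal C(\alpha_n\setminus\{a\})-\mathcal C(\alpha_n)\big).$$
Deleting a point in a fixed disc shows that $t\to0$.

Inserting a point in $\alpha_n$ lowers the cost by at most $t^{r+2}$. Indeed, the same insertion lowers the cost of $\alpha_n\setminus\{a\}$ at least as much, and the resulting set has at most $n$ points. In particular, $t>0$.

Put $h_t=t/\rho$, so that $fh_t^{r+2}=Zt^{r+2}$. The next two estimates hold for large $n$ on any set where, uniformly, $h_t(x)\to0$ and $\rho=(1+o(1))\rho(x)$ on $B(x,Mh_t(x))$ for each fixed $M$.

*Covering.* If $d(x,\alpha_n)\ge3Mh_t(x)$, inserting $x$ lowers the cost by at least
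$$\big(\omega(2Mh_t(x))-\omega(Mh_t(x))\big)\,P\big(B(x,Mh_t(x))\big)\ge cM^{r+2}t^{r+2}.$$
This is impossible for a large fixed $M$. Hence $d(x,\alpha_n)\le L_1h_t(x)$ for a constant $L_1$.

*Separation.* The covering estimate, applied near $a$, gives $V_a\subset B(a,2L_1h_t(a))$. If another point of $\alpha_n$ lies within $\theta h_t(a)$ of $a$, where $\theta\in(0,1]$ is fixed, then deleting $a$ costs at most
$$Ct^{r+2}\Big(\sup_{0\le y\le2L_1}\big((y+\theta)^r-y^r\big)+o(1)\Big).$$
For small $\theta$ this is less than $t^{r+2}$, which contradicts the definition of $t$. Hence $d(a,\alpha_n\setminus\{a\})\ge ch_t(a)$.

Apply these estimates first on a fixed disc. Covering gives $n\ge ct^{-2}$, and separation gives $\mathcal C(\alpha_n)\ge ct^r$. Therefore $c\varepsilon\le t\le C\varepsilon$. By (2.1), both estimates then hold on all of $\Omega_2$, and $\alpha_n$ is an $L$-net for a fixed $L$. ∎
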